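\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bb}{\mathfrak b}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Locally compact quantum groups from quantum cluster algebras]
{Locally compact quantum groups of all Dynkin types\\ from quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
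We prove that the totally positive part of every split real semisimple group has a
$q$-deformation, with $|q|=1$, that is a locally compact quantum group in the sense of
Kustermans and Vaes. Haar weights were previously known for the classical types.
Our construction is uniform and includes $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$.
The coproduct is a sequence of quantum mutations, and the Haar weight is a trace whose
density is an explicit monomial. The same proof treats all standard parabolic subgroups
and, in the simply laced case, a further family with $|q|\neq 1$.
\end{abstract}

\maketitle

\section{Introduction}

A locally compact quantum group \cite{KV} is a von Neumann algebra $M$ with a normal unital
$*$-homomorphism $\Delta: M\to M\otimes M$ and two normal semifinite faithful weights
$\varphi,\psi$ such that
\begin{align}
(\Delta\otimes\id)\Delta&=(\id\otimes\Delta)\Delta, \label{coass}\\
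\varphi\bigl((\omega\otimes\id)\Delta(x)\bigr)=\omega(1)\varphi(x),&\qquad
\psi\bigl((\id\otimes\omega)\Delta(x)\bigr)=\omega(1)\psi(x). \label{inv}
\end{align}
Here $\omega$ is any normal positive functional, and $x$ is any positive element of finite weight.
The antipode and the Pontryagin dual follow from these axioms.
The weights $\varphi$ and $\psi$ are the left and right \emph{Haar weights}.

It is a long-standing problem to realize the Drinfeld--Jimbo deformations of non-compact
real semisimple groups in this framework. Complex groups at real $q$ are obtained by the double
construction \cite{PW}. Real forms are harder, as the obstruction of \cite{W91} and its resolution
in \cite{KK} show for $SU_q(1,1)$. For split forms one needs $|q|=1$.
In rank one, the basic examples are the quantum $ax+b$ group \cite{WZ}, with Haar weights
given in \cite{VD,W03}, and Ip's $GL_q^+(2,\R)$ \cite{Ip}.
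De Commer, Schrader, Shapiro and Voigt \cite{DSSV} reached higher rank by quantizing the
totally positive part of $SL(N,\R)$ with cluster techniques.
De Commer, Janssens and Malfait \cite{DJM} recently obtained Haar weights for the classical types.
To our knowledge the exceptional types have remained open.

The purpose of this paper is to solve the problem for totally positive parts in all types at once.
Our starting point is the treatment of the tetrahedron equation by Inoue, Kuniba and Terashima
\cite{IKT}, which builds on \cite{SY}. There a move on reduced words is written as a sequence of mutations,
and is realized on $q$-Weyl algebras by quantum dilogarithms and a monomial part.
Two sequences of moves give the same transformation because they agree tropically.

The link with \eqref{coass} is easy to describe. Let $w$ be a reduced word of maximal length.
If we allow the additional move $ss\to s$, then $ww$ can be shortened to $w$.
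Fock and Goncharov \cite{FG06} showed that this expresses the group multiplication in cluster coordinates.
Coassociativity compares two ways of shortening $www$, just as the tetrahedron equation
compares two ways of rearranging a word of length six.
The new move discards a cluster coordinate, so the two resulting seeds need not be equal.
We therefore prove a periodicity theorem for a part of a seed (Theorem \ref{th:partial}).
Once the order of the moves is irrelevant, \eqref{inv} can be checked one letter at a time.
For one letter it is a Fourier identity for the quantum dilogarithm.

To state the result, let $G$ be a split semisimple adjoint group with simple roots
$\alpha_1,\dots,\alpha_n$, normalized so that $d_i=(\alpha_i,\alpha_i)/2\in\Z_{>0}$.
Set $q=\e^{\pi\ii\bb^2}$. Throughout we assume one of the following:
\begin{equation}\label{regime}
\text{(a) } \bb>0; \qquad
\text{(b) } |\bb|=1,\ \operatorname{Re}\bb>0, \text{ and all } d_i=1 .
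\end{equation}
Define a real vector $\varrho$ by
\begin{equation}\label{rho}
(\varrho,\alpha_i)=Q_i:=d_i\bb+\bb^{-1}.
\end{equation}
Let $I,J\subset\{1,\dots,n\}$ be subsets, not both empty, and let $w_I,w_J$ be the longest elements of the
corresponding parabolic subgroups of the Weyl group.
They label the subgroup $G_{I,J}$ generated by the Cartan subgroup and the root subgroups for
$\alpha_i$ $(i\in I)$ and $-\alpha_j$ $(j\in J)$.
This family contains $G$ and all its standard parabolic subgroups.
A reduced word $w$ for the pair $(w_I,w_J)$ gives cluster coordinates on the totally positive part of
$G_{I,J}$. Let $M_w$ be the von Neumann algebra generated by the quantized coordinates, and
let $\tr$ be its canonical trace.

\begin{theorem}\label{th:main}
With the coproduct \eqref{Delta}, $M_w$ is a locally compact quantum group.
Up to isomorphism it does not depend on $w$. Its left Haar weight is
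\[
\varphi(x)=\tr\bigl(\e^{\pi\hat h}\,x\,\e^{\pi\hat h}\bigr),
\]
where $\hat h$ is the linear combination \eqref{hform} of the logarithms of the coordinates.
For $G_{I,J}=G$ the weight $\varphi$ is also right invariant.
\end{theorem}

In case (a) the coordinates are positive operators. In case (b) with $\bb\ne1$ we have $|q|\neq1$,
and the coordinates are normal operators whose spectra are spirals, as for the quantum $az+b$
groups of \cite{So}. We are not aware of earlier examples of this kind in higher rank.
The proof does not use \cite{DSSV,DJM}, and we do not compare our presentation with theirs.

Section \ref{s:qca} reviews mutations and proves the partial periodicity theorem.
Section \ref{s:delta} constructs $\Delta$ and proves \eqref{coass}.
Section \ref{s:haar} constructs the Haar weights and completes the proof of Theorem \ref{th:main}.
Section \ref{s:me} shows that the algebraic form of $\Delta$ is the Drinfeld--Jimbo coproduct on matrix elements.
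Appendix \ref{app} contains the formulas for the quantum dilogarithm.

\section{Quantum cluster algebra}\label{s:qca}

\subsection{Seeds and Weyl operators}

A \emph{seed} $\Sigma$ consists of a real vector space $V$ with a finite basis $(e_k)$,
a skew-symmetric form $\pr{\,}{\,}$, and positive integers $d_k$.
The indices $k$ are called vertices, and each is either \emph{mutable} or \emph{frozen}.
We require $b_{lk}:=\pr{e_l}{e_k}/d_k$ to be an integer unless both vertices are frozen.

Let $M(\Sigma)$ be the von Neumann algebra on $L^2(V)$ generated by the unitaries
$(U(v)\xi)(x)=\e^{-\pi\ii\pr vx}\xi(x-v)$ for $v\in V$. Writing $U(tv)=\e^{2\pi\ii t\hat v}$, we have
\begin{equation}\label{weyl}
U(u)U(v)=\e^{-\pi\ii\pr uv}U(u+v),\qquad
U(u)\,\hat v\,U(u)^{-1}=\hat v-\pr uv .
\end{equation}
The operators $Y_v=\e^{2\pi\bb\hat v}$ obey the $q$-Weyl relations $Y_uY_v=q^{\pr uv}Y_{u+v}$.
The algebra $M(\Sigma)$ has a normal semifinite faithful trace with
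$\tr(a^*a)=\|\xi\|_2^2$ for $a=\int\xi(v)U(v)\,dv$, where $dv$ is normalized by the basis.

An injective linear map preserving the forms induces a normal unital embedding of these
algebras, because a regular representation restricts to a multiple of a regular representation.
We denote the embedding by the same letter. A bijection of determinant $\pm1$ preserves the trace.

\subsection{Mutation}

For a mutable vertex $k$ and a sign $\varepsilon$, define $\tau_{k,\varepsilon}:V'\to V$ by
\begin{equation}\label{tau}
e_k'\mapsto -e_k,\qquad e_l'\mapsto e_l+[\varepsilon b_{lk}]_+e_k\quad(l\ne k),
\end{equation}
where $[a]_+=\max(a,0)$. The pullback of the form does not depend on $\varepsilon$, and defines the
mutated seed $\Sigma'$. The classical $y$-variables transform by
\begin{equation}\label{ymut}
y_k'=y_k^{-1},\qquad y_l'=y_l\bigl(1+y_k^{-\operatorname{sgn}b_{lk}}\bigr)^{-b_{lk}}\quad(l\neq k).
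\end{equation}
With the non-compact quantum dilogarithm of Appendix \ref{app}, put
$\Theta_d(x)=\Phi_{\sqrt d\,\bb}(-x/\sqrt d)$.
By \eqref{regime}, $|\Theta_d(x)|=1$ for real $x$.
The quantum mutation \cite{FG09} is the isomorphism $M(\Sigma')\to M(\Sigma)$ given by
\begin{equation}\label{mut}
\mu_k^*=\Ad\bigl(\Theta_{d_k}(\hat e_k)\bigr)\circ\tau_{k,-}
=\Ad\bigl(\Theta_{d_k}(-\hat e_k)^{-1}\bigr)\circ\tau_{k,+}.
\end{equation}
The two decompositions agree by \eqref{inversion}. They show that mutation is involutive and
preserves the trace.

There is also an algebraic version, which we use only in Section \ref{s:me}.
Take $q$ to be an indeterminate and adjoin its rational powers.
Let $\mathcal T(\Sigma)$ be the quantum torus spanned by the $Y_v$, where $v$ is rational and
$\pr v{e_k}\in d_k\Z$ for all mutable $k$.
Replace $\Theta_{d_k}(\hat e_k)$ in \eqref{mut} by $\prod_{m\ge0}(1+q^{(2m+1)d_k}Y_{-e_k})$.
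This gives an isomorphism of the skew fields of fractions. The conjugation acts by
\begin{equation}\label{adY}
Y_v\mapsto Y_v \quad\text{if } \pr v{e_k}=0,\qquad
Y_v\mapsto Y_v+Y_{v-e_k}\quad\text{if } \pr v{e_k}=-d_k ,
\end{equation}
in accordance with \eqref{shift}.

\subsection{Sequences of mutations}

Let $\nu$ be a sequence of mutations from $\Sigma$ to $\Sigma'$.
Consider the cluster algebra on the mutable vertices with principal coefficients at $\Sigma$.
Each mutable vertex $j$ of $\Sigma'$ carries a cluster variable with an $F$-polynomial $F_j(y)$.
The separation formula \cite{FZ07} reads
\begin{equation}\label{sep}
y_k'=y^{c_k}\prod_{j\ \mathrm{mutable}}F_j(y)^{b'_{kj}} .
\end{equation}
It holds for frozen $k$ as well. We have $F_j=1$ for an initial cluster variable.
Every $F_j$ has constant term $1$, and the nonzero entries of $c_k$ have a common sign, called
the \emph{tropical sign} \cite{GHKK}.

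At each step of $\nu$, choose the decomposition \eqref{mut} given by the tropical sign, and move all
monomial parts to the right. This gives
\begin{equation}\label{Ktau}
\nu^*=\Ad(K_\nu)\circ\tau_\nu,\qquad \tau_\nu(e'_k)=c_k\in V,
\end{equation}
where $K_\nu$ is a product of quantum dilogarithms of linear combinations of the mutable $\hat e_j$.
See \cite{KN} or \cite[Sec.~2]{IKT}. We need three known results, all valid for skew-symmetrizable
exchange matrices.

\begin{theorem}\label{th:known}
\begin{enumerate}
\item \textup{(\cite{FG09,KN,Na})} If the cluster of $\Sigma'$ is a permutation of the initial cluster,
then $K_\nu$ is a scalar. This holds for $\bb>0$ and in the algebraic version.
\item \textup{(\cite{CKQ})} A cluster monomial in non-initial cluster variables is determined by its
$F$-polynomial.
\item \textup{(\cite{CL})} The seeds whose clusters contain a given set of cluster variables form a
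connected subgraph of the exchange graph.
\end{enumerate}
\end{theorem}

Part (1) extends to case (b) of \eqref{regime}. Indeed, by Appendix \ref{app}, each factor of $K_\nu$ is
a holomorphic function of $\bb$ on $\operatorname{Re}\bb>0$ with values in bounded operators.

\subsection{Partial periodicity}

Theorem \ref{th:known}(1) requires the whole seed to return. The next theorem applies when only some of the
$y$-variables return. Related classical statements appear in \cite{CKQ}.

\begin{theorem}\label{th:partial}
Let $\nu$ be a sequence of mutations from $\Sigma$ to $\Sigma'$, and let $S$ be a set of vertices of $\Sigma$.
Suppose that for each $k\in S$ there is a vertex $k'$ of $\Sigma'$ with $y'_{k'}=y_k$.
Suppose also that whenever $k'$ is mutable, $b'_{l'k'}\ne0$ for some $l\in S$. Then
\[
\nu^*(\hat e'_{k'})=\hat e_k\qquad(k\in S).
\]
In the algebraic version, $\nu^*(Y_{e'_{k'}})=Y_{e_k}$.
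\end{theorem}

\begin{proof}
Let $N$ be the set of mutable vertices of $\Sigma'$ whose cluster variables are not initial.
Fix $k\in S$. By \eqref{sep}, $\prod_{j\in N}F_j^{b'_{k'j}}$ is a Laurent monomial.
Its value at $y=0$ is $1$, so
\[
\prod_{j\in N}F_j^{[b'_{k'j}]_+}=\prod_{j\in N}F_j^{[-b'_{k'j}]_+}.
\]
Theorem \ref{th:known}(2) and the algebraic independence of a cluster give
\begin{equation}\label{decouple}
b'_{k'j}=0\qquad(k\in S,\ j\in N).
\end{equation}
By the second hypothesis, no $k'$ lies in $N$.

By Theorem \ref{th:known}(3), we can continue $\nu$ by mutations at vertices of $N$ until the cluster
is a permutation of the initial one. These mutations preserve \eqref{decouple}.
Hence they change neither $y'_{k'}$ nor $\nu^*(\hat e'_{k'})$.
For the extended sequence $K_\nu$ is a scalar. Also $c_{k'}=e_k$, because $y'_{k'}=y_k$.
The claim follows from \eqref{Ktau}. The algebraic version has the same proof.
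\end{proof}

\section{Cluster transformation $\Delta$}\label{s:delta}

\subsection{Words and seeds}

We recall the seeds of \cite{FG06}. A \emph{letter} is a symbol $s=\varepsilon i$ with $\varepsilon=\pm$ and
$1\le i\le n$. Given a word $w=s_1\cdots s_L$, draw $n$ horizontal lines. Going from left to right, put a dot
on line $i$ for each letter $\pm i$. The dots cut the lines into \emph{segments}, and these are the vertices of a seed
$\Sigma_w$. A segment on line $j$ has multiplier $d_j$. The leftmost and rightmost segments on line $j$
are denoted by $f_j$ and $g_j$, and are frozen. The other segments are mutable and are called \emph{inner}.

For a single letter $s=\varepsilon i$, write $l,r$ for the left and right segments on line $i$, and $m_j$ for
line $j\neq i$. The form on $V_s$ is
\begin{equation}\label{form}
\pr rl=\varepsilon d_i,\qquad
\pr r{m_j}=-\pr l{m_j}=\tfrac{\varepsilon}{2}(\alpha_i,\alpha_j),\qquad \pr{m_j}{m_k}=0 .
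\end{equation}
For a general word, identify each segment with the sum of its pieces in
$V_{s_1}\oplus\dots\oplus V_{s_L}$, and restrict the form to their span $V_w$.
Put $M_w=M(\Sigma_w)$. Cutting a word into subwords gives normal embeddings such as
\begin{equation}\label{kappa}
\kappa: M_{ww'}\longrightarrow M_w\otimes M_{w'} .
\end{equation}
They do not depend on the order of the cuts, and we denote all of them by $\kappa$.
Let $T_j\in V_w$ be the sum of the segments on line $j$. Then $\pr{T_j}{T_k}=0$.

Let $x_{\pm i}(t)$ be the root subgroups of $G$ and $\omega_j^\vee$ the fundamental coweights.
The \emph{evaluation} $\ev_w(y)\in G$ is the product $x_{s_1}(1)\cdots x_{s_L}(1)$ with a factor
$\omega_j^\vee(y_e)$ inserted at the position of each segment $e$ on line $j$.
This is unambiguous, since $\omega_j^\vee$ commutes with $x_{\pm i}$ for $i\ne j$.

We call $w$ \emph{reduced} for a pair $(u,v)$ of Weyl group elements if its positive letters form a
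reduced word of $u$ and its negative letters form a reduced word of $v$.
In that case $\ev_w$ is injective on positive $y$ \cite{FZ99}.

\subsection{Moves as compositions of mutations}

We use three moves on subwords:
\begin{enumerate}
\item[(M1)] $(i)(-j)\leftrightarrow(-j)(i)$;
\item[(M2)] a braid relation $sts\cdots\leftrightarrow tst\cdots$ between two letters of the same sign;
\item[(M3)] $ss\to s$.
\end{enumerate}
Any two reduced words for the same pair are connected by (M1) and (M2).

\begin{theorem}[{\cite[Sec.~3]{FG06}}]\label{th:FG}
A move $w\to w'$ of type \textup{(M1)} or \textup{(M2)} is realized by a possibly empty sequence of mutations
at inner segments of the subword, followed by a relabeling of these segments.
A move \textup{(M3)} is realized by the mutation at the segment between the two letters, followed by the
deletion of that vertex. In each case the resulting seed is $\Sigma_{w'}$, and $\ev_{w'}(y')=\ev_w(y)$.
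\end{theorem}

For (M1) there is one mutation if $i=j$ and none otherwise. We never need the explicit sequences for (M2).

The deletion of a vertex corresponds to an inclusion of von Neumann algebras.
Thus a sequence of moves $\gamma:w\to w'$ defines a normal unital embedding
$\gamma^*:M_{w'}\to M_w$.
Applying $\gamma$ inside a longer word gives a sequence $p\gamma p':pwp'\to pw'p'$, and
\begin{equation}\label{local}
\kappa\circ(p\gamma p')^*=(\id\otimes\gamma^*\otimes\id)\circ\kappa .
\end{equation}
To see this, note that a segment of $pwp'$ contains at most one segment of $w$.
Only that part pairs with the inner segments of $w$, so \eqref{tau} and \eqref{mut} commute with $\kappa$.

\begin{proposition}\label{pr:path}
Let $w$ be any word and let $w'$ be a reduced word. Any two sequences of moves
$\gamma_1,\gamma_2:w\to w'$ satisfy $\gamma_1^*=\gamma_2^*$.
\end{proposition}

\begin{proof}
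Keep the vertices that (M3) would delete. Then $\gamma_1$ and $\gamma_2$ become sequences of mutations
from $\Sigma_w$ to two seeds $\Sigma_1$ and $\Sigma_2$, each containing $\Sigma_{w'}$ as a full subseed.
The retained vertices are never mutated again, so they have no effect on this subseed.

Let $y^{(1)}$ and $y^{(2)}$ be the classical variables on the two copies of $\Sigma_{w'}$.
By Theorem \ref{th:FG}, $\ev_{w'}(y^{(1)})=\ev_w(y)=\ev_{w'}(y^{(2)})$.
Since $w'$ is reduced, $y^{(1)}=y^{(2)}$ for positive $y$, and hence identically.
By \eqref{form}, each inner segment of $w'$ pairs nontrivially with its left neighbor on the same line.
So Theorem \ref{th:partial} applies to the sequence $\Sigma_1\to\Sigma_w\to\Sigma_2$, with $S$ the set of
segments of $w'$. It gives $\gamma_1^*(\hat e)=\gamma_2^*(\hat e)$ for every segment $e$ of $w'$.
These operators generate $M_{w'}$.
\end{proof}

\begin{remark}
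For reduced words of the longest element in types $A_3$ and $C_3$, Proposition \ref{pr:path} contains the
tetrahedron and 3D reflection equations for the cluster transformations of the Fock--Goncharov quiver \cite{SY,IKT2}.
Sequences of the moves (M2) and (M3) are the Demazure weaves of \cite{CGGS}.
\end{remark}

\subsection{$\Delta$ is coassociative}

Fix a reduced word $w=s_1\cdots s_L$ for $(w_I,w_J)$, and put $M=M_w$.
For each letter $s$ of $w$, the moves (M1) and (M2) transform $w$ into a word beginning with $s$.
Hence there is a sequence
\begin{equation}\label{gammas}
\gamma_s:\quad sw\longrightarrow ssw''\longrightarrow sw''\longrightarrow w ,
\end{equation}
in which the last step reverses the first. Absorbing $s_L,\dots,s_1$ in turn, we get a sequence
$\gamma:ww\to w$. Define
\begin{equation}\label{Delta}
\Delta=\kappa\circ\gamma^*: M\longrightarrow M\otimes M .
\end{equation}
By Proposition \ref{pr:path}, every sequence $ww\to w$ gives the same map.

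\begin{proposition}\label{pr:coass}
The map $\Delta$ satisfies \eqref{coass}. Up to isomorphism, $(M,\Delta)$ does not depend on $w$.
\end{proposition}

\begin{proof}
By \eqref{local},
\[
(\Delta\otimes\id)\Delta=\kappa\circ(\gamma w)^*\gamma^*,\qquad
(\id\otimes\Delta)\Delta=\kappa\circ(w\gamma)^*\gamma^* .
\]
Both maps come from sequences $www\to w$, so they agree by Proposition \ref{pr:path}.
If $w'$ is another reduced word for $(w_I,w_J)$, compare $ww\to w\to w'$ with $ww\to w'w'\to w'$ in the same way.
\end{proof}

\section{Haar weights}\label{s:haar}

\subsection{The density}

Let $w=s_1\cdots s_L$ be a word. Put $A_0=B_0=\varrho$. If $s_p=+i$, obtain $A_p$ from $A_{p-1}$ by the reflection
in $\alpha_i$, and set $B_p=B_{p-1}$. If $s_p=-i$, reflect $B_{p-1}$ and keep $A_{p-1}$.
Define $h=\sum_e h_e\,e\in V_w$ by
\begin{equation}\label{hform}
\sum_{j=1}^n h_{e(j,p)}\,\alpha_j=A_p-B_p\qquad(0\le p\le L),
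\end{equation}
where $e(j,p)$ is the segment on line $j$ just after the $p$-th letter, and $e(j,0)=f_j$.
This is consistent, since a letter $\pm i$ changes only the coefficient of $\alpha_i$.

\begin{lemma}\label{le:h}
The vector $h$ is the unique element of $V_w$ such that
\begin{equation}\label{hcond}
h_{f_j}=0\ \text{ for all } j,\qquad \pr he=0\ \text{ for inner } e,\qquad
\pr h{f_j}=-Q_j\ \text{ if line $j$ has a dot}.
\end{equation}
Moreover $\pr h{g_j}=\frac12(A_L+B_L,\alpha_j)$ if line $j$ has a dot.
\end{lemma}

\begin{proof}
Given the first condition, the unknowns are the coefficients of the segments beginning at the letters.
The equations are indexed by the segments ending at the letters.
The equation for the $p$-th letter involves only the first $p$ unknowns, and the $p$-th one has coefficient
$\pm d_i$. This proves uniqueness.

Put $H_p=A_p-B_p$ and $P_p=A_p+B_p$, and let $s_p=\varepsilon i$.
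By \eqref{form}, the pairings of $h$ with the pieces $l$, $r$, $m_j$ in $V_{s_p}$ are, respectively,
\begin{gather*}
\tfrac\varepsilon2(H_p,\alpha_i)=-\tfrac12(P_{p-1},\alpha_i),\qquad
-\tfrac\varepsilon2(H_{p-1},\alpha_i)=\tfrac12(P_p,\alpha_i),\\
\tfrac\varepsilon2(H_p-H_{p-1},\alpha_j)=\tfrac12(P_p-P_{p-1},\alpha_j).
\end{gather*}
The sum over the pieces of a segment telescopes. It equals $0$ for an inner segment,
$-\frac12(P_0,\alpha_j)=-Q_j$ for $f_j$, and $\frac12(P_L,\alpha_j)$ for $g_j$.
\end{proof}

Let $\varphi_w$ be the weight on $M_w$ with density $\e^{2\pi\hat h}$ relative to $\tr$.
The density is a positive nonsingular self-adjoint operator affiliated with $M_w$.
So $\varphi_w$ is normal, semifinite and faithful \cite[Ch.~VIII]{Ta}.

\begin{lemma}\label{le:chart}
If $\gamma:w\to w'$ consists of moves \textup{(M1)} and \textup{(M2)}, then $\varphi_w\circ\gamma^*=\varphi_{w'}$.
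\end{lemma}

\begin{proof}
Write $\gamma^*=\Ad(K)\circ\tau$. The isometry $\tau$ maps the span of the inner segments onto the span
of the inner segments. It changes each frozen vector by an element of that span.
Hence it preserves the conditions \eqref{hcond}, and maps the vector $h$ of $w'$ to that of $w$.
The unitary $K$ commutes with $\hat h$ by \eqref{hcond}. Finally, $\gamma^*$ preserves the trace.
\end{proof}

\begin{example}
In type $A_1$, take $d_1=1$ and $w=(1)(-1)$, with inner segment $e$. Then $h=-Q_1e$.
In terms of the entries $t_{ab}$ of the matrix \eqref{mat2} below, the density is
$(t_{12}t_{21})^{1+\bb^{-2}}$. The classical Haar measure has density $t_{12}t_{21}$ relative to
$\prod dy/y$.
\end{example}

\begin{example}
For the Borel subgroup of $G_2$, take $(d_1,d_2)=(1,3)$ and $w=121212$.
Put $a=Q_1$ and $c=Q_2/3$. From left to right, the coefficients of $-h$ are
\[
0,\ a,\ 3a+3c,\ 4a+6c\quad\text{on line }1,\qquad
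0,\ a+c,\ 2a+3c,\ 2a+4c\quad\text{on line }2 .
\]
\end{example}

\subsection{One letter in terms of $q$-Weyl algebra}

Let $w$ begin with a positive letter $s=i$. Write $d=d_i$, $Q=Q_i$, $\Theta=\Theta_d$, $f=f_i$ and $\varphi=\varphi_w$.
The move $sw\to w$ of type (M3), followed by $\kappa$, gives a map
$\Delta_s:M_w\to M_s\otimes M_w$.

Represent $M_s$ on $\mathcal K=L^2(\R^n)$ so that $\hat T_j$ is multiplication by the coordinate $t_j$, and
\[
(U(ur)\xi)(t)=\xi(t-uc),\qquad c_j=\tfrac12(\alpha_i,\alpha_j).
\]
This consists of one canonical pair and $n-1$ central variables with Lebesgue spectrum.
So the representation is normal and faithful, by the Stone--von Neumann theorem.
For $t\in\R^n$, let $\beta_t$ be the automorphism of $M_w$ defined by
\[
\beta_t(U(v))=\e^{2\pi\ii\sum_jt_jv_{f_j}}U(v),
\]
where $v_{f_j}$ is the coefficient of $f_j$ in $v$.

The mutated segment is $e=r+f\in V_s\oplus V_w$. By \eqref{form}, it pairs nontrivially only with its two
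neighbors on line $i$. The left neighbor is $l$, with $\pr le=-d$, and the right neighbor pairs with $e$ to $d$.
Thus $\kappa\circ\tau_{e,-}$ sends $f_j$ to $T_j+f_j$, where $T_j\in V_s$, and fixes the other segments of $w$.
Therefore
\begin{equation}\label{Ds}
\Delta_s(x)=\Theta(\hat e)\,\beta(x)\,\Theta(\hat e)^{-1},
\end{equation}
where $\beta(x)\in L^\infty(\R^n)\otimes M_w$ is the function $t\mapsto\beta_t(x)$.

In rank one, the next lemma is the invariance of the Haar functional on the quantum plane \cite{Ip}.
Its mechanism goes back to the quantum $ax+b$ group \cite{WZ,VD,W03}.

\begin{lemma}\label{le:one}
Let $w$ begin with a letter $s$ of either sign. For $x\ge0$ with $\varphi(x)<\infty$, and for every
normal positive functional $\omega$ on $M_s$,
\[
\varphi\bigl((\omega\otimes\id)\Delta_s(x)\bigr)=\omega(1)\varphi(x).
\]
\end{lemma}

\begin{proof}
We take $s$ positive until the last step.

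\emph{Step 1: the GNS map.}
Let $\mathfrak N=\{y\in M_w:\varphi(y^*y)<\infty\}$, and put $\Lambda(y)=y\,\e^{\pi\hat h}\in L^2(M_w,\tr)$ for
$y\in\mathfrak N$. Then $\|\Lambda(y)\|^2=\varphi(y^*y)$. The map $\Lambda$ is closed for the $\sigma$-weak and weak
topologies \cite[Ch.~VII]{Ta}.
Since $h_{f_j}=0$, the automorphism $\beta_t$ fixes $\hat h$. It preserves $\tr$, so it acts unitarily on $L^2(M_w,\tr)$.
Using also $\pr hf=-Q$ and \eqref{weyl}, we get
\begin{equation}\label{gns}
\Lambda(\beta_t(y))=\beta_t\Lambda(y),\qquad
\Lambda\bigl(yU(uf)\bigr)=\e^{-\pi Qu}\Lambda(y)U(uf).
\end{equation}
Put $p_m(x)=\e^{-x^2/m}$. Integrating the second formula against a Gaussian gives
\begin{equation}\label{core}
\Lambda\bigl(y\,p_m(\hat f)\bigr)=\Lambda(y)\,p_m(\hat f+\ii Q/2)\longrightarrow\Lambda(y)\qquad(m\to\infty).
\end{equation}

\emph{Step 2: reduction to a unitary operator.}
On $\mathcal K\otimes L^2(M_w,\tr)$, let $\mathsf B$ be the unitary that acts by $\beta_t$ over the point $t$.
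Let $\e^{2\pi\ii uD}$ be the one-parameter group that acts by $U(-ul)$ on the first factor and by right
multiplication by $U(uf)$ on the second.
For $\zeta,\xi\in\mathcal K$, write $X_{\zeta,\xi}$ for the matrix coefficient of an operator $X$ in the factor $\mathcal K$.
Given $y\in\mathfrak N$, put $Z=\beta(y)\Theta(\hat e)^{-1}$. We claim that
\begin{equation}\label{claim}
Z_{\zeta,\xi}\in\mathfrak N,\qquad
\Lambda(Z_{\zeta,\xi})=\bigl(\mathsf B\,\Theta(D)\bigr)_{\zeta,\xi}\,\Lambda(y).
\end{equation}
Assume this. By \eqref{Ds}, $Z^*Z=\Delta_s(y^*y)$. For an orthonormal basis $(\zeta_k)$ of $\mathcal K$, the normality of
$\varphi$ gives
\[
\varphi\bigl(\Delta_s(y^*y)_{\xi,\xi}\bigr)=\sum_k\|\Lambda(Z_{\zeta_k,\xi})\|^2
=\|\mathsf B\,\Theta(D)(\xi\otimes\Lambda(y))\|^2=\|\xi\|^2\varphi(y^*y).
\]
Every $\omega$ is a sum of vector functionals, so the lemma follows with $y=x^{1/2}$.

\emph{Step 3: proof of \eqref{claim}.}
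By \eqref{core} and the closedness of $\Lambda$, we may assume that $\xi,\zeta\in C_c^\infty(\R^n)$ and
$y=y_0\,p_m(\hat f)$ with $y_0\in\mathfrak N$.
We have $\beta(U(uf))=U(uT_i)\otimes U(uf)$. Since $T_i=l+r$ and $\pr r{T_i}=d$, we also have
$U(-uT_i)U(ur)=\e^{-\pi\ii du^2}U(-ul)$. Hence
\[
z(u):=\bigl(\beta(y)U(ue)\bigr)_{\zeta,\xi}
=\e^{-\pi\ii du^2}\int\overline{\zeta(t)}\,\bigl(U(-ul)\xi\bigr)(t)\;\beta_t\bigl(yU(uf)\bigr)\,dt .
\]
By \eqref{gns} and closedness, $z(u)\in\mathfrak N$ and
\begin{equation}\label{Lz}
\Lambda(z(u))=\e^{-\pi\ii du^2-\pi Qu}\,\bigl(\mathsf B\,\e^{2\pi\ii uD}\bigr)_{\zeta,\xi}\,\Lambda(y).
\end{equation}
Both $z(u)$ and $\Lambda(z(u))$ are smooth in norm, because of the factor $p_m$.
They have compact support, because $U(-ul)$ translates the support of $\xi$ by $uc$ and $c\ne0$.

For a bounded continuous function $F$, let $\widetilde F$ be the distribution with
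$F(x)=\int\widetilde F(u)\e^{2\pi\ii ux}du$. It pairs with a smooth compactly supported
function $a$ with values in a Banach space by the Bochner integral
\[
(\widetilde F,a)=\int F(x)\Bigl(\int a(u)\e^{-2\pi\ii ux}du\Bigr)dx .
\]
If $a(u)$ is a matrix coefficient of a unitary group $\e^{2\pi\ii uX}$, then by the spectral theorem
$(\widetilde F,a)$ is the same matrix coefficient of $F(X)$.
Thus $Z_{\zeta,\xi}=(\widetilde{\Theta^{-1}},z)$. The closed map $\Lambda$ commutes with both integrals, so
$\Lambda(Z_{\zeta,\xi})=(\widetilde{\Theta^{-1}},\Lambda\circ z)$. By \eqref{fourier},
\[
\e^{-\pi\ii du^2-\pi Qu}\,\widetilde{\Theta^{-1}}(u)=\widetilde\Theta(u).
\]
Together with \eqref{Lz}, this proves \eqref{claim}.

\emph{Step 4: negative letters.}
Changing the signs of all the letters of a word negates the form.
So $U(v)\mapsto U(v)$ extends to a conjugate-linear, trace-preserving $*$-isomorphism between the two algebras.
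It sends $\hat v$ to $-\hat v$, and $\Theta(\hat e)$ to $\Theta(-\hat e)^{-1}$.
It therefore exchanges the two decompositions in \eqref{mut}, and intertwines $\Delta_s$ with $\Delta_{-s}$.
By \eqref{hform}, the change of signs also negates $h$. Hence the isomorphism matches the two weights.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{pr:coass}, it remains to prove \eqref{inv}.
Let $w=s_1\cdots s_L$ be reduced for $(w_I,w_J)$, and let $\varphi=\varphi_w$.
For any letter $s$ of $w$, put $\Delta_s=\kappa\circ\gamma_s^*$, with $\gamma_s$ as in \eqref{gammas}.
By Lemma \ref{le:chart} and \eqref{local}, the conclusion of Lemma \ref{le:one} holds for $\Delta_s$.
Embed the first factor of $M\otimes M$ in $M_{s_1}\otimes\dots\otimes M_{s_L}$ by $\kappa$. Then
\begin{equation}\label{factor}
(\kappa\otimes\id)\Delta=(\id^{\otimes(L-1)}\otimes\Delta_{s_L})\cdots(\id\otimes\Delta_{s_2})\,\Delta_{s_1}.
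\end{equation}

Fix $x\geq 0$ with $\varphi(x)<\infty$. On the tensor product of the Hilbert spaces of the $M_{s_p}$, consider
\[
\mathcal Q(\xi)=\varphi\Bigl(\bigl((\kappa\otimes\id)\Delta(x)\bigr)_{\xi,\xi}\Bigr).
\]
This is a lower semicontinuous quadratic form with values in $[0,\infty]$.
By \eqref{factor} and $L$ applications of Lemma \ref{le:one}, $\mathcal Q(\xi)=\varphi(x)\|\xi\|^2$ for every product
vector $\xi$. Polarization in each factor extends this equality to the algebraic tensor product.
By lower semicontinuity, $\mathcal Q(\xi)\le\varphi(x)\|\xi\|^2$ for all $\xi$.
Thus $\mathcal Q$ is bounded, and equality holds everywhere by continuity.
Since $\kappa$ is normal and injective, every normal positive functional on $M$ is a sum of such vector
functionals. So $\varphi$ is left invariant.

Next, reverse a word and change the signs of its letters. This exchanges $l$ and $r$ and preserves \eqref{form}.
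It takes the move (M3) at the left end to the move (M3) at the right end.
The mirror image of Lemma \ref{le:h} gives a unique $h'\in V_w$ with
\begin{equation}\label{hright}
h'_{g_j}=0\ \text{ for all } j,\qquad \pr{h'}e=0\ \text{ for inner } e,\qquad
\pr{h'}{g_j}=-Q_j\ \text{ if line $j$ has a dot}.
\end{equation}
Let $\psi$ be the weight with density $\e^{2\pi\hat h'}$. The proof of Lemma \ref{le:chart} applies to $\psi$, and so does
the mirror image of Lemma \ref{le:one}.
By Proposition \ref{pr:path}, we may compute $\Delta$ by absorbing the letters of the second copy of $w$ into the
first. The argument above then shows that $\psi$ is right invariant.

Finally, let $I=J=\{1,\dots,n\}$. Then $A_L=B_L=-\varrho$.
By \eqref{hform} and Lemma \ref{le:h}, the vector $h$ satisfies \eqref{hright}. Hence $h'=h$ and $\psi=\varphi$.
\end{proof}

\begin{remark}
The modular group of $\varphi$ is $\sigma_t=\Ad\,U(th)$. The mirror image of \eqref{hform} gives
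$\sum_jh'_{f_j}\alpha_j=w_J\varrho-w_I\varrho$. By \eqref{hcond} and \eqref{weyl},
\[
\psi\circ\sigma_t=\e^{2\pi t\pr h{h'}}\psi,\qquad \pr h{h'}=(\varrho,\,w_I\varrho-w_J\varrho).
\]
For the positive Borel subgroup the factor is $\e^{-4\pi t(\varrho,\varrho)}$. So its scaling constant is
nontrivial in every type.
\end{remark}

\section{Matrix elements}\label{s:me}

By Theorem \ref{th:FG}, the classical limit of $\Delta$ is the multiplication of $G_{I,J}$.
We now show that the deformation is the Drinfeld--Jimbo one. In this section all maps are taken in their
algebraic version. We write $\mathcal T_w=\mathcal T(\Sigma_w)$, and extend $T(\alpha_j)=T_j$ linearly to weights.

Let $\mathcal O_q$ be the Hopf algebra of matrix elements of the finite-dimensional $U_q(\mathfrak g)$-modules of
type $1$, with coproduct $\Delta_{\mathcal O}$. Restriction to the $i$-th Levi subalgebra of rank one maps $\mathcal O_q$
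to the tensor product of $\mathcal O_{q^{d_i}}(SL_2)$ and the group algebra of the rational weights $\chi\perp\alpha_i$.
We use the convention $t_{11}t_{12}=q^{d_i}t_{12}t_{11}$ for the generators of the first factor.
Define homomorphisms $\ev^q_{\pm i}:\mathcal O_q\to\mathcal T_{\pm i}$ by sending $\chi$ to $Y_{T(\chi)}$, and the
matrix $(t_{ab})$ to
\[
\begin{pmatrix}Y_{(l+r)/2}&Y_{(l-r)/2}\\0&Y_{-(l+r)/2}\end{pmatrix}\ \text{ for } +i,\qquad
\begin{pmatrix}Y_{(l+r)/2}&0\\Y_{(r-l)/2}&Y_{-(l+r)/2}\end{pmatrix}\ \text{ for } -i .
\]
The defining relations follow from \eqref{form}.
Let $\ev^q_w$ be the iterated coproduct followed by $\ev^q_{s_1}\otimes\dots\otimes\ev^q_{s_L}$.
Its image lies in $\mathcal T_w$, because the right weight of each tensor factor equals the left weight of the next.
For positive words these are versions of Feigin's homomorphisms; compare \cite{Be}.

\begin{proposition}\label{pr:DJ}
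For every sequence of moves $\gamma:w\to w'$ we have $\gamma^*\circ\ev^q_{w'}=\ev^q_w$.
In particular, if $w$ is reduced for $(w_I,w_J)$, then
\[
\Delta\circ\ev^q_w=(\ev^q_w\otimes\ev^q_w)\circ\Delta_{\mathcal O}.
\]
\end{proposition}

\begin{proof}
By \eqref{local}, we may assume that $\gamma$ is a single move and that $w$ is the subword it acts on.

Suppose first that only the letters $\pm i$ occur. Call the segments on line $i$ $l,e,r$, and write
$[\pm\pm\pm]$ for $Y_{(\pm l\pm e\pm r)/2}$. The images of $(t_{ab})$ are
\begin{align}
(i)(i):&\quad\begin{pmatrix}[+++]&[++-]+[+--]\\0&[---]\end{pmatrix},\label{mat1}\\
(i)(-i):&\quad\begin{pmatrix}[+++]+[+-+]&[+--]\\ {[--+]}&[---]\end{pmatrix},\label{mat2}\\
(-i)(i):&\quad\begin{pmatrix}[+++]&[++-]\\ {[-++]}&[-+-]+[---]\end{pmatrix}.\label{mat3}
\end{align}
For $(i)(i)\to(i)$, the monomial part $\tau_{e,-}$ is $(l',r')\mapsto(l+e,r)$.
Then \eqref{adY} takes the matrix of one letter to \eqref{mat1}. The move $(-i)(-i)\to(-i)$ is the mirror image.
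For $(i)(-i)\to(-i)(i)$, the monomial part is $(l',e',r')\mapsto(l+e,-e,r+e)$.
Then \eqref{adY} takes the entries $t_{11},t_{12},t_{21}$ of \eqref{mat3} to those of \eqref{mat2}.
The fourth entry is determined by the quantum determinant. In all these cases $Y_{T(\chi)}$ is fixed.

In the remaining moves, no line carries letters of both signs.
Then $\ev^q_w$ and $\ev^q_{w'}$ factor through restriction to the subalgebra generated by the Cartan part and
the Chevalley generators of the two letters.
By the nondegeneracy of the Drinfeld pairing, the image of $\mathcal O_q$ under this restriction is generated by
the characters $\e^\mu$ and one element $z_s$ for each of the two letters $s=\varepsilon i$, with coproduct
$z_s\otimes1+\e^{\varepsilon\alpha_i}\otimes z_s$.

We have $\ev^q_w(\e^\mu)=Y_{T(\mu)}$, and $T(\mu)$ pairs trivially with all inner segments.
So $\gamma^*$ sends $Y_{T(\mu)}$ to a single $Y_v$, and Theorem \ref{th:FG} shows that $v=T(\mu)$.
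Now let $e_0=f_i,e_1,\dots,e_m$ be the segments on line $i$. After rescaling $z_s$,
\begin{equation}\label{feigin}
\ev^q_w(z_s)=\sum_{k=0}^{m-1}Y_{\varepsilon(e_0+\dots+e_k)} .
\end{equation}
These segments form the seed of the word $s^m$ in rank one. By the case (M3) already treated, \eqref{feigin} is
the image of $Y_{\varepsilon f_i}$ under the mutations at $e_1,\dots,e_{m-1}$. The same holds for $w'$.
The two classical $y$-variables at $f_i$ obtained in this way are equal, since they are the same function of
$\ev_w(y)=\ev_{w'}(y')$. Theorem \ref{th:partial} with $S=\{f_i\}$ gives
$\gamma^*\ev^q_{w'}(z_s)=\ev^q_w(z_s)$.

The last assertion follows from $\kappa\circ\ev^q_{ww}=(\ev^q_w\otimes\ev^q_w)\circ\Delta_{\mathcal O}$.
\end{proof}

\section{Conclusion}

We have quantized the totally positive part of every split real semisimple group, and of each subgroup $G_{I,J}$,
as a locally compact quantum group with explicit Haar weights.
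Coassociativity follows from a periodicity principle that extends the one behind the tetrahedron equation.
Invariance follows from the Fourier transform of one quantum dilogarithm.
Beyond Theorem \ref{th:FG}, no step distinguishes between Dynkin types.

The construction does not quantize the whole group $G(\R)$, which would require coordinates of both signs.
It would be interesting to know whether the quantum exponential function used in \cite{WZ} satisfies an analogue of
Theorem \ref{th:known}(1) that is sufficient for this purpose.

\appendix

\section{Fourier transform of the non-compact quantum dilogarithm}\label{app}

For $\operatorname{Re}\bb>0$ put $\eta=(\bb+\bb^{-1})/2$. Faddeev's function is defined near the real line by
\[
\Phi_\bb(x)=\exp\left(\frac14\int_{\R+\ii0}\frac{\e^{-2\ii xz}}{\sinh(\bb z)\sinh(z/\bb)}\frac{dz}{z}\right).
\]
It has modulus one on $\R$ if $\bb>0$ or $|\bb|=1$. It satisfies \cite{FKV}
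\begin{align}
\Phi_\bb(x)\Phi_\bb(-x)&=\e^{\pi\ii x^2-\pi\ii(1-2\eta^2)/6},\label{inversion}\\
\Phi_\bb(x-\ii\bb/2)&=(1+\e^{2\pi\bb x})\,\Phi_\bb(x+\ii\bb/2).\label{shift}
\end{align}
For real $x$, $\Phi_\bb(x)^{\pm1}$ is holomorphic in $\bb$. It is bounded in $x$, locally uniformly in $\bb$.
For $x\le0$ the bound follows from the integral, and for $x>0$ from \eqref{inversion}.

Let $\phi_\pm(u)=\int\Phi_\bb(x)^{\pm1}\e^{2\pi\ii ux}dx$. Here $\operatorname{Im}u$ is small and negative, and the
half-line $x>0$ is tilted slightly into $\pm\operatorname{Im}x>0$, where the integrand has Gaussian decay.
By \cite{FKV} (see also \cite[App.~D]{IKT}),
\[
\phi_+(u)=\frac{C\,\e^{-2\pi\eta u}}{\Phi_\bb(-u-\ii\eta)},\qquad
\phi_-(u)=C^{-1}\e^{2\pi\eta u}\,\Phi_\bb(u+\ii\eta),\qquad C=\e^{-\pi\ii(4\eta^2+1)/12}.
\]
With \eqref{inversion}, this gives $\phi_+(u)=\e^{-\pi\ii u^2-2\pi\eta u}\phi_-(u)$.

The integral over the tilted half-line is entire in $u$. For real $u$ it is the Fourier transform of the
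restriction of $\Phi_\bb^{\pm1}$ to $x>0$, as one sees by inserting $\e^{-\delta x^2}$ and letting $\delta\downarrow0$.
As $\operatorname{Im}u\uparrow0$, the integral over $x<0$ converges in the sense of distributions to the Fourier
transform of the restriction to $x<0$.
So the relation between $\phi_+$ and $\phi_-$ holds for the Fourier transforms as distributions on $\R$.
Replacing $\bb$ by $\sqrt d\,\bb$ and $u$ by $\sqrt d\,u$, we obtain
\begin{equation}\label{fourier}
\widetilde{\Theta_d}(u)=\e^{-\pi\ii du^2-\pi(d\bb+\bb^{-1})u}\;\widetilde{\Theta_d^{-1}}(u).
\end{equation}

\end{document}
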